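\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\K}{\mathcal{K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\Top}{\operatorname{top}}
\newcommand{\lk}{\preceq_{\K}}
\newcommand{\ind}[1]{\downarrow_{#1}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\N}{\mathfrak{N}}

\begin{document}

\title[Categoricity without amalgamation]{Shelah's Categoricity Conjecture for classes with countable L\"owenheim--Skolem number and no maximal models}
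\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Assuming GCH and instances of diamond, we prove Shelah's Categoricity Conjecture, with its original threshold, for abstract elementary classes which have countable L\"owenheim--Skolem number and no maximal models. We assume neither amalgamation nor tameness, and the categoricity cardinal need not be a successor.

In fact, categoricity in one $\lambda\geq\aleph_\omega$ implies categoricity in every cardinal $\geq\min\{\lambda,\beth_{(2^{\aleph_0})^+}\}$. The bound $\aleph_\omega$ is optimal, and under the same set-theoretic hypothesis the conjecture fails if maximal models are allowed.
\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of abstract elementary classes (AECs) was created in order to attack the following statement.

\begin{conjecture}[Shelah]\label{conj}
If an AEC $\K$ is categorical in some cardinal $\geq\beth_{(2^{\LS(\K)})^+}$, then it is categorical in every such cardinal.
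\end{conjecture}

The classical approximations assume the amalgamation property. Shelah \cite{Sh394} transferred categoricity downward from a large successor. Grossberg and VanDieren \cite{GrVa} transferred it upward from one successor, for classes which are also tame. Building on joint work with Shelah \cite{ShVa}, Vasey removed tameness and the successor hypothesis at the price of some cardinal arithmetic.

\begin{fact}[Corollary 9.7 of \cite{Vas}]\label{vasey}
Assume that $2^\kappa<2^{\kappa^+}$ for all infinite $\kappa$. Let $\K$ be an AEC with amalgamation and arbitrarily large models. If $\K$ is categorical in some $\lambda\geq\LS(\K)^{+\omega}$, then it is categorical in every cardinal $\geq\min\{\lambda,\beth_{(2^{\LS(\K)})^+}\}$.
\end{fact}

For arbitrary AECs the picture changed recently. The preprint \cite{OA1} proves in ZFC that categoricity transfers above some threshold depending only on $\LS(\K)$, but gives no bound for this threshold. (Esp\'{\i}ndola \cite{Es} had announced an eventual categoricity theorem earlier.) The companion preprint shows that Conjecture \ref{conj} itself needs some hypothesis on the class. We use neither preprint in our proofs.

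\begin{fact}[\cite{OA2}]\label{counterexample}
Assume CH. There is an AEC with $\LS(\K)=\aleph_0$ which is categorical in all large cardinals but not in $\beth_{(2^{\aleph_0})^+}$.
\end{fact}

So the question is which hypothesis is needed. In 1999 Shelah and Villaveces \cite{ShVi} proposed to assume only that $\K$ has \emph{no maximal models}, that is, that every model has a proper extension, and to allow GCH and diamond principles. VanDieren \cite{Va} continued this program. These papers derive forms of superstability but no categoricity transfer. Vasey \cite{Vas} later showed, under similar set-theoretic hypotheses, that the categoricity cardinals of such a class are either bounded or include all large cardinals. His argument gives no explicit threshold either.

We complete the program for classes with countable L\"owenheim--Skolem number. Put $H:=\beth_{(2^{\aleph_0})^+}$, and let $(*)$ be the following statement, which holds in $L$ by \cite{Je}:
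\[
\tag{$*$}\text{GCH, and }\diamondsuit(\{\delta<\omega_{n+1}\mid\cf\delta=\omega_n\})\text{ for every }n<\omega.
\]

\begin{theorem}\label{main}
Assume $(*)$. Let $\K$ be an AEC with $\LS(\K)=\aleph_0$ and no maximal models. If $\K$ is categorical in some $\lambda\geq\aleph_\omega$, then $\K$ is categorical in every cardinal $\geq\min\{\lambda,H\}$, and the models of these cardinalities have the amalgamation property. In particular, Conjecture \ref{conj} holds for $\K$.
\end{theorem}

Since $(*)$ implies CH, Fact \ref{counterexample} shows that the hypothesis on maximal models cannot be omitted. The Hart--Shelah classes \cite{HaSh,BaKo} have no maximal models and are categorical exactly up to $\aleph_n$, so $\aleph_\omega$ cannot be lowered.

The proof finds a subclass $\K^*$ which satisfies the structural hypotheses of \cite{GrVa}: it has amalgamation, joint embedding and arbitrarily large models, and it is tame. Its members are the directed unions of copies of one generic countable model. At the outset we do not know that $\K^*$ has large models, so we cannot apply categoricity to it. All we know is that its small members embed in an Ehrenfeucht--Mostowski model of $\K$. Diamond then produces amalgams in $\K$, and these need not lie in $\K^*$. The two kinds of amalgamation do agree for countable models. We therefore use diamond to carry amalgamation in $\K$ from $\aleph_n$ down to $\aleph_0$, gaining one dimension at each step, and then carry amalgamation in $\K^*$ back up.

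Trading dimension against cardinality is Shelah's method from \cite{Sh87}, which was developed for AECs in \cite{Sh09,ShVa}. The combination of diamonds with Ehrenfeucht--Mostowski models comes from \cite{ShVi}. Building a generic countable model from types of finite tuples follows \cite[Chapter I]{Sh09} and \cite{ShVa0}. In place of forking we use a notion of independence which we extract from the open mapping theorem for Polish groups.

Section \ref{s:cubes} treats countable diagrams of models, Section \ref{s:up} goes up in cardinality, and Section \ref{s:diamond} goes up in dimension. Theorem \ref{main} is proved in Sections \ref{s:main} and \ref{s:down}.

\section{Preliminaries}

From now on we assume $(*)$, and $\K$ and $\lambda$ are as in Theorem \ref{main}. We ignore finite models. Tuples are finite. See \cite{Ba} for the basic theory of AECs.

Fix an Ehrenfeucht--Mostowski blueprint for $\K$ in a countable vocabulary, and let $F(L)\in\K$ be the model it generates over the linear order $L$. Each tuple in $F(L)$ is given by terms applied to an increasing tuple from $L$, its \emph{support}. Order embeddings induce $\K$-embeddings. As there are no maximal models, every model of cardinality $\leq\lambda$ extends to one of cardinality $\lambda$, and hence embeds in $F(\lambda)$.

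\begin{lemma}\label{compress}
Let $\rho\leq\lambda$ be infinite and let $L\subseteq\lambda$ have cardinality $\leq\rho$. There is $W\in\K$ of cardinality $\rho$ extending $F(L)$ such that every $N$ of cardinality $\leq\rho$ with $F(L)\lk N\lk F(\lambda)$ embeds in $W$ over $F(L)$. In particular, $\K$ has a universal model in $\rho$.
\end{lemma}

\begin{proof}
The lexicographic order $\rho^{<\omega}$ embeds every ordinal below $\rho^+$. Form $L^+$ by inserting a copy of it immediately below each point of $L$, and one more at the end. If $L\subseteq L'\subseteq\lambda$ and $|L'|\leq\rho$, then $L'$ embeds in $L^+$ over $L$. Let $W:=F(L^+)$.
\end{proof}

The model $F(\lambda)$ is isomorphic to $F(I)$ for an ordered field $I$, so it has only countably many orbits of tuples. For a countable $M\in\K$ and $\bar a\in M$, let $O(\bar a,M)$ be the set of orbits of the tuples $f(\bar a)$, as $f$ ranges over the $\K$-embeddings of $M$ in $F(\lambda)$. This set is nonempty and can only shrink when $M$ grows. Call $\bar a$ \emph{frozen} in $M$ if $O(\bar a,N)=O(\bar a,M)$ for every countable extension $N$ of $M$. In that case $O(\bar a,M)$ is the \emph{color} of $\bar a$.

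\begin{definition}
A countable model $M$ is \emph{rich} if all its tuples are frozen and, whenever $\bar a\in M$ and $\bar ab$ is frozen in an extension of $M$, there is $b'\in M$ such that $\bar ab'$ has the color of $\bar ab$. Let $\K^*$ be the class of $M\in\K$ in which every countable set is contained in a rich $\K$-submodel.
\end{definition}

\begin{lemma}\label{rich}
Every countable model has a rich extension, and the union of a countable chain of rich models is rich. If $M,N$ are rich and $\bar a\in M$, $\bar b\in N$ have the same color, then some isomorphism $M\cong N$ takes $\bar a$ to $\bar b$.
\end{lemma}

\begin{proof}
To freeze a tuple, go through the countably many orbits and exclude each one by an extension if that is possible. Suppose that $\bar a$ and $\bar b$ are frozen in $M$ and $N$ and that their colors meet. Then $M$ and $N$ embed in $F(\lambda)$ so that $\bar a$ and $\bar b$ have the same image, and hence the colors are equal. So there are countably many colors, and an $\omega$-chain produces a rich extension. The statement on unions is clear from the definition.

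For the last statement, let $a\in M$. The joint embedding just found gives an extension of $N$ in which some $\bar bb$ has the color of $\bar aa$. By richness we may take $b\in N$. Now go back and forth.
\end{proof}

Thus all rich models are isomorphic, $(\K^*,\lk)$ is an AEC with L\"owenheim--Skolem number $\aleph_0$, its countable members are the rich models, and its embeddings are $L_{\infty,\omega}$-elementary.

\begin{lemma}\label{firstdiamond}
Let $\rho<\aleph_\omega$ and let $A\in\K^*$ have cardinality $\rho$. Suppose that every member of $\K^*$ of cardinality $\rho$ embeds in $A$, and that for $\delta<\rho^+$ of cofinality $\rho$ the union of any $\delta$-chain of copies of $A$ is a copy of $A$. Then there are $W\in\K$ of cardinality $\rho$ and $e:A\to W$ such that $e$ extends to an embedding of every $B\in\K^*$ of cardinality $\rho$ with $A\lk B$.
\end{lemma}

\begin{proof}
By Lemma \ref{compress} it is enough to find such an $e$ into a universal model $W$ of cardinality $\rho^+$. Suppose there is none. Build a continuous chain $\langle B_\alpha\mid\alpha<\rho^+\rangle$ in $\K^*$ whose successor members are copies of $A$. If $\cf\delta=\rho$, then $B_\delta\cong A$. If in addition the diamond sequence offers an embedding $f_\delta:B_\delta\to W$, choose $B_{\delta+1}$ so that $f_\delta$ does not extend to it. The union of the chain has an embedding $f$ into $W$, and $f\restriction B_\delta=f_\delta$ for some such $\delta$. This is a contradiction.
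\end{proof}

Take $\rho=\aleph_0$ and extend $W$ to a rich model. We see that rich models can be amalgamated over rich models, and that each rich $M$ has a rich extension which is \emph{universal}: every countable extension of $M$ embeds in it over $M$. A \emph{limit extension} of $M$ is the union of an $\omega$-chain of rich models which starts at $M$ and in which each member is universal over the one before.

\begin{notation}
The letter $\N$ denotes an elementary submodel of a large $H(\theta)$ which contains the objects under discussion. A \emph{filtration} of length $\kappa$ is obtained by intersecting objects of size $\leq\kappa$ with a continuous chain of such models $\N_\alpha$, of size $|\alpha|+\aleph_0$, whose union includes the objects as subsets.
\end{notation}

\section{Countable cubes}\label{s:cubes}

\begin{definition}
An \emph{$n$-cube} is a family $Q=\langle Q_s\mid s\subseteq n\rangle$ of members of $\K^*$ such that $Q_s\lk Q_t$ for $s\subseteq t$, and $Q_s\cap Q_t=Q_{s\cap t}$. The $Q_s$ are its \emph{faces}, and $\Top Q:=Q_n$. An \emph{$n$-boundary} is such a family indexed by the proper subsets of $n$; we identify it with the union of its faces. The boundary of $Q$ is written $\partial Q$. An \emph{embedding} is an injection which preserves and reflects membership in each face and is a $\K$-embedding on each face.

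For a cube or boundary $D$, let $D|s$ be the $|s|$-cube $\langle D_t\mid t\subseteq s\rangle$, with $s$ enumerated increasingly. If $D$ has dimension $n+1$, put $D^-:=D|n$ and let $D^+$ be the family of faces $D_{s\cup\{n\}}$. So $D^+$ is an $n$-cube if $D$ is a cube, and an $n$-boundary if $D$ is a boundary.
\end{definition}

By recursion on $n$ we shall define an isomorphism class of countable $n$-cubes, called \emph{standard}, and a relation $T\ind{D}D'$ between a model $T$ and $n$-boundaries $D,D'$. The recursion passes stage $n$ provided that a statement $(U_n)$ holds. Section \ref{s:diamond} will show that it always does.

At stage $0$ the boundary is empty, the standard cubes are the rich models, and the relation $\downarrow$ always holds. The results below are then trivial or contained in Lemma \ref{rich}. For the rest of this section let $n\geq1$, and suppose that the stages below $n$ have been passed. All the results of this section may therefore be used in dimensions below $n$.

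\begin{definition}
View a cube as its top model with predicates for the faces. It is \emph{regular} if it is $L_{\infty,\omega}$-equivalent to the standard cube of its dimension. An embedding of regular cubes is \emph{strong} if it is $L_{\infty,\omega}$-elementary. A boundary $D$ is regular if every $D|s$ is, and an embedding of boundaries is strong if it is strong on every $D|s$. We write $\leq$ for strong inclusion. \emph{Henceforth all boundaries are regular and all embeddings of boundaries are strong.}
\end{definition}

Countable regular cubes are standard. Regular cubes and boundaries are closed under unions of $\leq$-chains, and $D\cap\N\leq D$. If $D$ is an $n$-boundary, then $D^+$ is regular and $\partial D^-\leq D^+$, by Lemma \ref{standard}(3) in lower dimensions.

\begin{definition}
Every member of $\K^*$ is a \emph{filling} of the empty boundary. A model $B\in\K^*$ is a filling of an $n$-boundary $D$ if each face of $D$ is a $\K$-submodel of $B$, $B$ is a filling of $D^+$, and
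\[
\Top D^-\ind{\partial D^-}D^+ .
\]
Let $(U_n)$ be the statement that any two countable fillings of a countable $n$-boundary $D$ can be amalgamated over $D$ in a rich model.
\end{definition}

\begin{lemma}\label{boundaries}\
\begin{enumerate}
\item There is exactly one countable $n$-boundary up to isomorphism. If $D\leq D'$ are countable and $\bar c\in D$, then some isomorphism $D\cong D'$ fixes $\bar c$.
\item A countable $n$-boundary has a filling. A filling of $D$ is a filling of every $D_0\leq D$. A model which fills every member of a $\leq$-chain fills its union.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Boundaries, and isomorphisms between them, can be built one face at a time by Lemma \ref{standard}(1). Given $\bar c$, work from the larger faces down to enlarge it to a finite set $C$ such that, for each $s$, the tuple $C\cap D_s$ obeys over $\partial(D'|s)$ a scheme based in $C\cap\partial(D|s)$. This is possible by Lemma \ref{calculus}(7). Lemma \ref{standard}(1) now lets us build the isomorphism so that it fixes $C$.

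(2) Existence follows from Proposition \ref{twins}(2) and Lemma \ref{calculus}(5). If $D_0\leq D$, then $\Top D_0^-\ind{\partial D_0^-}\partial D^-$ by Lemma \ref{calculus}(7), and the second statement follows from Lemma \ref{calculus}(2). The third then follows from Lemma \ref{calculus}(3).
\end{proof}

Assume $(U_n)$ for the remainder of the section. Let $D$ be a countable $n$-boundary. Tuples in countable fillings of $D$ have the same \emph{type} over $D$ if the fillings have a rich amalgam over $D$ which identifies the tuples. This is an equivalence relation because rich models amalgamate. In an uncountable filling, types are computed in rich submodels. Call a countable filling $B$ \emph{full} if, for every $\bar a\in B$, every type over $D$ in more variables which extends $\tp(\bar a/D)$ is realized by some $\bar a\bar b\in B$. A limit extension of any countable filling is full. The \emph{standard} $n$-cubes are the countable boundaries together with a full filling.

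\begin{lemma}\label{standard}
Let $Q,Q'$ be standard $n$-cubes.
\begin{enumerate}
\item An isomorphism $\partial Q\cong\partial Q'$ which carries the type of $\bar a\in\Top Q$ to that of $\bar a'\in\Top Q'$ extends to an isomorphism $Q\cong Q'$ taking $\bar a$ to $\bar a'$. In particular, every isomorphism of the boundaries extends.
\item There are countably many types over $\partial Q$, and each is invariant under $\Aut(\partial Q/\bar c)$ for some tuple $\bar c\in\partial Q$.
\item $Q^+$ is standard and $Q^-\leq Q^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is a back-and-forth argument; $(U_n)$ says that the empty tuples have the same type. It follows that every countable filling embeds in $\Top Q$ over $\partial Q$, so every type is $\tp(\bar a/\partial Q)$ for some $\bar a\in\Top Q$. By (1), restriction $\Aut(Q)\to\Aut(\partial Q)$ is a continuous surjective homomorphism of Polish groups. Such a map is open \cite[Theorem 1.2.6]{BeKe}. So the image of the stabilizer of $\bar a$ contains some $\Aut(\partial Q/\bar c)$, which proves (2). For (3), $\Top Q$ is by (1) a limit extension of a filling of $\partial Q^+$, so $Q^+$ is standard. The definition of filling and Lemma \ref{calculus}(7) give $Q^-\leq Q^+$.
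\end{proof}

\begin{definition}
Let $p$ be a type over $D$ which is invariant under $\Aut(D/\bar c)$. Whenever $(D',\bar c)\cong(D,\bar c)$, the type $p$ has a well-defined copy $\p|D'$ over $D'$. We call $\p$ a \emph{scheme based on $\bar c$}. A tuple \emph{obeys} $\p$ over a boundary $D'$, of any size, if it realizes $\p|D_0$ for every countable $D_0\leq D'$ containing $\bar c$.

Let $D\leq D'$, let $B$ be a filling of $D'$, and let $T\lk B$ be a filling of $D$. We write $T\ind{D}D'$ if every tuple in $T$ obeys over $D'$ a scheme based in $D$.
\end{definition}

It is not yet clear that the types $\p|D'$ are compatible with each other. To prove this we need long chains of boundaries.

\begin{lemma}\label{steps}
Every countable $n$-boundary $D$ has a countable extension $D^u$ in which every countable $D'\geq D$ embeds over $D$.
\end{lemma}

\begin{proof}
Call $D''\geq D$ \emph{ample} if for each $s\subsetneq n$ the pair $(D|s,D''|s)$ is a regular $(|s|+1)$-cube. Two countable ample extensions are isomorphic over $D$, by Lemma \ref{standard}(1) applied one face at a time. So it suffices to extend a given $D'\geq D$ to an ample extension $D''$ of $D$.

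Suppose $D''_t$ has been chosen for all $t\subsetneq s$. These faces form a boundary $E\geq\partial(D'|s)$. By Proposition \ref{twins}(2) in dimension $|s|$, there is a filling $B$ of $E$ in which $D'_s\ind{\partial(D'|s)}E$. By Lemma \ref{calculus}(7) and (2), $D_s\ind{\partial(D|s)}E$. So $B$ fills the $(|s|+1)$-boundary formed by $D|s$ and $E$. Extend $B$ to the top $D''_s$ of a regular cube with this boundary. Then $D''|s$ is regular by Lemma \ref{standard}(3), and $D'|s\leq D''|s$ by Lemma \ref{calculus}(7).
\end{proof}

As with models, we can now speak of limit extensions of a countable boundary $D$. Any two are isomorphic over $D$, and a limit extension of $D'\geq D$ is a limit extension of $D$.

\begin{proposition}\label{twins}
Let $D\leq D'$ be countable $n$-boundaries.
\begin{enumerate}
\item If $\p$ is based in $D$, then $\p|D'$ extends $\p|D$.
\item Every countable filling $T$ of $D$ embeds over $D$ in a filling of $D'$ so that $T\ind{D}D'$.
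\end{enumerate}
\end{proposition}

\begin{proof}
Build continuous chains $\langle D_\alpha,B_\alpha\mid\alpha<\omega_1\rangle$ of countable boundaries and fillings, with $D_{\alpha+1}$ universal over $D_\alpha$ and $B_{\alpha+1}$ universal over $B_\alpha$. Successor steps use $(U_n)$ and limit steps use Lemma \ref{boundaries}(2). We may assume that $B:=\bigcup_\alpha B_\alpha\lk F(L)$, where $L\subseteq\lambda$ is the union of a continuous chain of countable sets $L_\alpha$ with $B_\alpha\subseteq F(L_\alpha)$. Let $L^+$ be as in the proof of Lemma \ref{compress}, with blocks $\omega^{<\omega}$, and let $I\supseteq L^+$ be a saturated dense order of size $\aleph_1$.

For $z\in L$, the \emph{$\alpha$-marker} of $z$ is the least element of $L_\alpha\cup\{\infty\}$ which is $\geq z$. For $\bar a\in B$, an \emph{$\alpha$-description} of $\bar a$ consists of:
\begin{itemize}
\item terms which give $\bar a$ from a support $\bar z$;
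\item the $\alpha$-markers of the entries of $\bar z$, and the list of those entries which lie in $L_\alpha$;
\item a scheme $\p$ based in $D_\alpha$ with $\tp(\bar a/D_\alpha)=\p|D_\alpha$.
\end{itemize}
Let $\N$ be countable and $\delta:=\N\cap\omega_1$. There are only countably many schemes based on a given tuple, so every $\delta$-description is coded in $\N$. The set of limit $\alpha$ at which it describes some tuple belongs to $\N$ and contains $\delta$, so it is unbounded. Hence every $\bar a\in B_{\delta+1}$, with support $\bar z$ and scheme $\p$, has a \emph{twin}: a tuple $\bar a'\in B$, with support $\bar z'$, which has the same description at a limit $\delta'>\delta$.

(1) Every type $\p|D_\delta$ is realized by some $\bar a\in B_{\delta+1}$. The tuples $\bar z$ and $\bar z'$ have the same order type over $L_\delta$. So an automorphism $\sigma$ of $F(I)$ fixes $B_\delta$ and takes $\bar a'$ to $\bar a$. Choose $B_\beta$ containing $\bar a$ and $\bar a'$. A countable submodel of $F(I)$ containing $B_\beta\cup\sigma[B_\beta]$ has a rich extension, so $\tp(\bar a'/D_\delta)=\tp(\bar a/D_\delta)$. Thus $\p|D_{\delta'}$ extends $\p|D_\delta$. Since $D_{\delta'}$ is a limit extension of $D_\delta$, statement (1) holds for all limit extensions. In general, apply it to $D$ and to $D'$ inside a limit extension of $D'$.

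(2) Embed $L_{\delta+1}$ in $L^+$ over $L_\delta$, sending each new point into the block immediately below its $\delta$-marker. Let $j$ be the induced embedding of $B_{\delta+1}$ in $F(I)$. If $\bar a\in B_{\delta+1}$ has twin $\bar a'$, then $j(\bar z)$ and $\bar z'$ have the same order type over $L_{\delta+1}$. So an automorphism of $F(I)$ fixes $B_{\delta+1}$ and takes $\bar a'$ to $j(\bar a)$. By (1), $\bar a'$ realizes $\p|D_{\delta+1}$. Hence $F(I)$ has a rich submodel which extends $B_{\delta+1}$ and in which $j(\bar a)$ realizes $\p|D_{\delta+1}$.

Take a countable submodel of $F(I)$ containing $j[B_{\delta+1}]$ and one such rich model for each $\bar a$, and extend it to a rich model. There $j[B_{\delta+1}]\ind{D_\delta}D_{\delta+1}$. This suffices, since we may assume that $D=D_\delta$, that $D'\leq D_{\delta+1}$ and that $T\lk j[B_{\delta+1}]$.
\end{proof}

\begin{lemma}\label{calculus}
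The following hold for $n$-boundaries of any size, inside any filling.
\begin{enumerate}
\item Every tuple obeys some scheme over $D$. If it obeys $\p$ over $D$, and obeys over $D'\geq D$ some scheme based in $D$, then it obeys $\p$ over $D'$.
\item If $T\lk T'$, $T\ind{D}D'$ and $T'\ind{D'}D''$, then $T\ind{D}D''$.
\item A tuple which obeys $\p$ over every member of a chain obeys $\p$ over its union.
\item If $B$ fills $D$, then $B\cap\N\ind{D\cap\N}D$.
\item If $T\ind{D}D'$, then $T\cap D'=D$.
\item Let $T\ind{D}D'$ hold in $X$. If $T'\ind{T}X$, where $T$ and $X$ are viewed as $1$-boundaries, then $T'\ind{D}D'$.
\item An inclusion $Q\subseteq Q'$ of regular $n$-cubes is strong if and only if $\partial Q\leq\partial Q'$ and $\Top Q\ind{\partial Q}\partial Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two schemes which are based in a countable $D_0$ and agree on $D_0$ agree on every countable extension, since by Lemma \ref{boundaries}(1) the extension is isomorphic to $D_0$ over both bases. This gives the second half of (1). If $\bar a$ obeyed no scheme over $D$, we could find countable $D_0\leq D_1\leq\cdots\leq D$ such that a scheme for $\tp(\bar a/D_i)$ fails on $D_{i+1}$. But a scheme for the type of $\bar a$ over $\bigcup_iD_i$ is based in some $D_i$, contradicting Proposition \ref{twins}(1). Items (2), (3) and (4) follow from (1). For (5), the copies of a type not realized in the boundary are not realized in the boundary.

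(6) Let $\bar b\in T'$ obey over $X$ a scheme $\rr$ based on $\bar d\in T$, and let $\bar d$ obey over $D'$ a scheme based on $\bar c\in D$. Let $g:D_0\cong D_1$ fix $\bar c$, where $D_0,D_1\leq D'$ are countable. Choose rich $X_i\lk X$ containing $D_i$ and $\bar d$. As $g$ preserves the type of $\bar d$, we can embed $X_0$ and $X_1$ in a rich $Y$ so as to identify the two copies of $\bar d$, and to identify $D_0$ with $D_1$ along $g$. The type $\rr|Y$ extends both $\tp(\bar b/X_0)$ and $\tp(\bar b/X_1)$. So $g$ preserves the type of $\bar b$. Hence $\bar b$ obeys over $D'$ a scheme based on $\bar c$.

(7) By (2) and (4) we may assume the cubes countable. Let $\bar a\in\Top Q$ obey $\p$, based on $\bar c$, over $\partial Q$. If $Q\leq Q'$, an isomorphism $Q\cong Q'$ fixing $\bar a\bar c$ shows that $\bar a$ realizes $\p|\partial Q'$. Conversely, if $\bar a$ realizes $\p|\partial Q'$, then Lemmas \ref{boundaries}(1) and \ref{standard}(1) give an isomorphism $Q\cong Q'$ fixing $\bar a$.
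\end{proof}

This completes stage $n$.

\section{Uncountable cubes}\label{s:up}

\begin{definition}
In the following statements all boundaries have dimension $n$, all objects have size $\leq\kappa$, and all amalgams are in $\K^*$.
\begin{itemize}
\item[$U(n,\kappa)$:] Any two fillings of $D$ can be amalgamated over $D$.
\item[$E(n,\kappa)$:] If $D\leq D'$ and $T$ fills $D$, then $T$ embeds over $D$ in a filling of $D'$ so that $T\ind{D}D'$. We call this \emph{extending $T$ freely over $D'$}.
\item[$V(n,\kappa)$:] Any two fillings of $D'$ in which $T\ind{D}D'$ can be amalgamated over $T\cup D'$.
\end{itemize}
\end{definition}

Thus $U(n,\aleph_0)$ is $(U_n)$, and it implies $E(n,\aleph_0)$. Both $U(1,\kappa)$ and $V(0,\kappa)$ say that $\K^*$ has amalgamation in cardinalities $\leq\kappa$.

\begin{lemma}\label{enlarge}
Let $n\geq1$. Assume $(U_k)$ and $E(k,\kappa)$ for $1\leq k\leq n$.
\begin{enumerate}
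\item A filling of size $\leq\kappa$ of a boundary $D$ of dimension $\leq n$ extends to the top of a regular cube of size $\leq\kappa$ with boundary $D$.
\item $U(n+1,\kappa)$ implies $V(n,\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B$ be the filling. Suppose that $\rr$ is a scheme based in $D$, in variables $\bar x\bar y$, and that $\bar a\in B$ obeys its restriction to $\bar x$. Take a countable $\N$ containing these. In a rich extension $B'$ of $B\cap\N$ there is $\bar b$ such that $\bar a\bar b$ realizes $\rr|(D\cap\N)$. By $E(1,\kappa)$ we may place $B'$ so that $B'\ind{B\cap\N}B$. Then $\bar a\bar b$ obeys $\rr$ over $D$, by Lemma \ref{calculus}(4), (6) and (1). There are at most $\kappa$ pairs $(\bar a,\rr)$, so a chain argument gives an extension $B^*$ of size $\leq\kappa$ in which every such pair has a witness $\bar b$. For countable $\N$, the filling $B^*\cap\N$ of $D\cap\N$ is full. So the cube is regular.

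(2) Let $T\ind{D}D'$ hold in both $X_0$ and $X_1$. By (1), extend $T$ to the top $T'$ of a regular cube with boundary $D$. Using (1) and $E(k,\kappa)$, the construction in Lemma \ref{steps} extends $D'$ to an ample extension $D''$ of $D$. Then $T'$ and $D''$ form a regular $(n+1)$-boundary. Amalgamate $X_i$ with $T'$ so that $T'\ind{T}X_i$, and extend the result freely over $D''$. By Lemma \ref{calculus}(6) and (2), $T'\ind{D}D''$. So each $X_i$ extends to a filling of that $(n+1)$-boundary, and $U(n+1,\kappa)$ applies.
\end{proof}

\begin{lemma}\label{up}
Let $\kappa$ be uncountable. Assume $(U_k)$ for $k\leq n$, and assume $E(n,\rho)$ and $V(n,\rho)$ for all infinite $\rho<\kappa$. Then $U(n,\kappa)$ and $E(n,\kappa)$ hold.
\end{lemma}

\begin{proof}
Let $B^0,B^1$ fill $D$, and take a filtration $\langle D_\alpha,B^0_\alpha,B^1_\alpha\mid\alpha<\kappa\rangle$. By Lemma \ref{calculus}(4), $B^i_\alpha\ind{D_\alpha}D_{\alpha+1}$. We build a continuous chain of amalgams $C_\alpha$ of $B^0_\alpha$ and $B^1_\alpha$ over $D_\alpha$, of size $|\alpha|+\aleph_0$. For $C_0$ use $(U_n)$. Given $C_\alpha$, extend it freely over $D_{\alpha+1}$. In the resulting model we again have $B^i_\alpha\ind{D_\alpha}D_{\alpha+1}$. So by $V$ we can amalgamate it with $B^i_{\alpha+1}$ over $B^i_\alpha\cup D_{\alpha+1}$, first for $i=0$ and then for $i=1$. The union of the chain witnesses $U(n,\kappa)$.

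Now let $D\leq D'$, let $T$ fill $D$, and take a filtration of all three. We build a continuous chain of fillings $C_\alpha$ of $D'_\alpha$ in which $T_\alpha\ind{D_\alpha}D'_\alpha$. Given $C_\alpha$, extend $C_\alpha$ and $T_{\alpha+1}$, separately, freely over $D'_{\alpha+1}$. By Lemma \ref{calculus}(2), $T_\alpha\ind{D_\alpha}D'_{\alpha+1}$ holds in both models. By $V$ they have an amalgam $C_{\alpha+1}$ over $T_\alpha\cup D'_{\alpha+1}$. At limit stages, including $\kappa$, use Lemma \ref{calculus}(3).
\end{proof}

Induction on the cardinal, alternating the two lemmas, gives the following.

\begin{corollary}\label{triangle}
Assume $(U_k)$ for $k\leq n$. Then $U(k,\aleph_j)$ and $E(k,\aleph_j)$ hold when $k\geq1$ and $k+j\leq n$, and $V(k,\aleph_j)$ holds when $k+j<n$. If $(U_k)$ holds for all $k$, then the three statements hold in all positive dimensions and all cardinals.
\end{corollary}

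\section{Raising the dimension}\label{s:diamond}

In this section we assume $(U_k)$ for $k\leq n$, where $n\geq1$, and we prove $(U_{n+1})$. Every use of $U$, $E$ and $V$ below is within the range of Corollary \ref{triangle}.

Call a $k$-boundary $D$ of size $\rho^+$ \emph{saturated} if, whenever $D_0\leq D$ and $D_0\leq D_1$ with $|D_1|\leq\rho$, the boundary $D_1$ embeds in $D$ over $D_0$. Every countable boundary will also be called saturated.

\begin{lemma}\label{saturated}
Let $k\geq1$ and $k+j\leq n+1$.
\begin{enumerate}
\item There is a saturated $k$-boundary of size $\aleph_j$, and it is unique up to isomorphism. Every $k$-boundary of size $\aleph_j$ embeds in it. A chain of copies of it, of length $\delta<\omega_{j+1}$ with $\cf\delta=\omega_j$, has a saturated union.
\item If $k\geq2$ and $E$ is this boundary, then $\partial E^-$ is the saturated $(k-1)$-boundary of size $\aleph_j$.
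\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0$ use Lemma \ref{boundaries}. Let $j\geq1$, and call a boundary \emph{small} if it has size $\leq\aleph_{j-1}$.

Small $k$-boundaries $D^0,D^1\geq D$ can be amalgamated over $D$ one face at a time. Indeed, suppose that the faces below $s$ have been amalgamated in a boundary $C$. Extend $D^0_s$ and $D^1_s$ freely over $C$, amalgamate the results over $D_s\cup C$ by $V(|s|,\aleph_{j-1})$, and apply Lemma \ref{enlarge}(1). The embeddings are strong by Lemma \ref{calculus}(7). Similarly, by $E$ and Lemma \ref{enlarge}(1), a small strong extension of a downward closed family of faces of $D$ can be completed to an extension of $D$. In particular every small boundary has a proper extension. Joint embedding holds because every boundary extends the countable one. Since $2^{\aleph_{j-1}}=\aleph_j$, the usual construction of homogeneous universal models gives (1).

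For (2), let $D_0\leq\partial E^-$ and $D_0\leq D_1$ be small. Choose a small $E_0\leq E$ with $D_0\leq\partial E_0^-$. Amalgamate $D_1$ with $\partial E_0^-$ over $D_0$, complete the amalgam to an extension of $E_0$, and embed this in $E$ over $E_0$.
\end{proof}

The next notion is the form of amalgamation which diamond provides. Note that $W$ is not required to be in $\K^*$.

\begin{definition}
A boundary $D$ of size $\rho$ is \emph{bounded} if there are $W\in\K$ of size $\leq\lambda$ and a map $e:D\to W$ which extends to a $\K$-embedding of every filling of $D$ of size $\rho$.
\end{definition}

By Lemma \ref{compress}, $W$ can then be taken to have size $\rho$.

\begin{proposition}\label{descent}
Let $k\geq1$, $k+j=n$ and $\rho=\aleph_j$. If the saturated $k$-boundary $D$ of size $\rho^+$ is bounded, then so is the saturated $(k+1)$-boundary $E$ of size $\rho$.
\end{proposition}

\begin{proof}
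Let $e:D\to W$ witness that $D$ is bounded, with $W$ of size $\rho^+$, and suppose that $E$ is not bounded. Put $R:=E^-$. We construct continuous chains $\langle D_\alpha,B_\alpha\mid\alpha<\rho^+\rangle$ of objects of size $\rho$ satisfying:
\begin{enumerate}
\item $D_\alpha\leq D$, the union of the $D_\alpha$ is $D$, and $D_{\alpha+1}$ is saturated;
\item $B_\alpha$ fills $D_\alpha$;
\item there is $B'_\alpha$ with $B_\alpha\lk B'_\alpha\lk B_{\alpha+1}$ and $B'_\alpha\ind{D_\alpha}D_{\alpha+1}$;
\item if $\alpha$ is a successor and $j=0$, then $B'_\alpha$ is universal over $B_\alpha$;
\item if $\alpha$ is a successor and $j\geq1$, then whenever $Y\lk B_\alpha$ and $Y\lk Y'$ are members of $\K^*$ of size $<\rho$, the model $B'_\alpha$ contains a copy of $Y'$ over $Y$ with $Y'\ind{Y}B_\alpha$.
\end{enumerate}
There are only $\rho$ requirements in (5), by GCH, and each can be met by $E(1,\rho)$. For (3) we use $E(k,\rho)$. By Lemma \ref{calculus}(2) and (3), $B'_\alpha\ind{D_\alpha}D_\beta$ for all $\beta>\alpha$.

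Let $\cf\delta=\rho$. By Lemma \ref{saturated}, $D_\delta\cong\partial R$, and we identify the two.

\begin{claim}\label{universal}
$\Top R$ embeds in $B_\delta$ over $D_\delta$.
\end{claim}

\begin{proof}[Proof of Claim \ref{universal}]
Suppose first that $j=0$. Let $\bar a\in B_\delta$, and let $\rr|D_\delta$ be a type in more variables extending $\tp(\bar a/D_\delta)$. Choose a successor $\alpha<\delta$ such that $\bar a\in B_\alpha$ and $\rr$ is based in $D_\alpha$. By (4), some $\bar a\bar b\in B'_\alpha$ realizes $\rr|D_\alpha$. It then realizes $\rr|D_\delta$. So $B_\delta$ is full, and Lemma \ref{standard}(1) applies.

Now let $j\geq1$. Take a filtration $\langle R_\gamma\mid\gamma<\rho\rangle$ of $R$, and put $T_\gamma:=\Top R_\gamma$. We embed the $T_\gamma$ in $B_\delta$ by an increasing chain of maps over $\partial R_\gamma$, in such a way that $T_\gamma\ind{\partial R_\gamma}D_\delta$. At limit stages take unions.

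Suppose $T_\gamma$ has been embedded. As $\cf\delta=\rho$, there is a successor $\alpha<\delta$ with $T_\gamma\subseteq B_\alpha$ and $\partial R_{\gamma+1}\subseteq D_\alpha$. By Lemma \ref{calculus}(4) there are $C\leq D_\alpha$ and $Y\lk B_\alpha$ of size $<\rho$ with $\partial R_{\gamma+1}\leq C$, $T_\gamma\lk Y$ and $Y\ind{C}D_\alpha$. Extend $T_{\gamma+1}$ freely over $C$. Both in the resulting model and in $Y$ we have $T_\gamma\ind{\partial R_\gamma}C$. So by $V(k,\aleph_{j-1})$ the two models have an amalgam $Y'$ over $T_\gamma\cup C$. By (5), place $Y'$ in $B'_\alpha$ with $Y'\ind{Y}B_\alpha$. Lemma \ref{calculus}(6) gives $Y'\ind{C}D_\alpha$, and then Lemma \ref{calculus}(2) gives $T_{\gamma+1}\ind{\partial R_{\gamma+1}}D_\delta$. The model $T_0$ is embedded in the same way, with $U$ in place of $V$.
\end{proof}

We can now describe the step at $\delta$. Fix $h:\Top R\to B_\delta$ as in the claim. As $D$ is saturated, we may also fix an embedding $g:E^+\to D$ over $D_\delta$. Suppose that the diamond sequence offers an embedding $f_\delta:B_\delta\to W$ which agrees with $e$ on $D_\delta$. Then
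\[
e_\delta:=(f_\delta\circ h)\cup(e\circ g)
\]
maps $E$ into $W$. Since $E$ is not bounded, it has a filling $X$ of size $\rho$ to which $e_\delta$ does not extend. Identify $\Top R$ and $E^+$ with their images under $h$ and $g$. By $E(1,\rho)$, amalgamate $B_\delta$ and $X$ so that $B_\delta\ind{\Top R}X$. As $X$ fills $E$, we have $\Top R\ind{D_\delta}E^+$, and hence $B_\delta\ind{D_\delta}E^+$ by Lemma \ref{calculus}(6). Choose $D_{\delta+1}\geq E^+$, and obtain $B_{\delta+1}$ by extending the amalgam freely over $D_{\delta+1}$. Condition (3) holds with $B'_\delta=B_\delta$.

The union $B$ of the $B_\alpha$ fills $D$. So $e$ extends to an embedding $f:B\to W$. By diamond, $f\restriction B_\delta=f_\delta$ for some $\delta$ of cofinality $\rho$. Then $f\restriction X$ extends $e_\delta$, contrary to the choice of $X$.
\end{proof}

\begin{corollary}\label{allU}
$(U_n)$ holds for every $n$.
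\end{corollary}

\begin{proof}
$(U_1)$ is amalgamation for rich models. Assume $(U_k)$ for $k\leq n$. By Lemma \ref{saturated}(1) and Lemma \ref{firstdiamond}, the saturated $1$-boundary of size $\aleph_n$ is bounded. After $n$ applications of Proposition \ref{descent}, so is the countable $(n+1)$-boundary. Any two of its countable fillings therefore have an amalgam in $\K$. This amalgam can be taken countable, and so it extends to a rich model.
\end{proof}

\section{The Main Result}\label{s:main}

\begin{theorem}\label{structure}
The class $\K^*$ has amalgamation, joint embedding and no maximal models, and it is $\aleph_0$-tame. It contains every member of $\K$ of cardinality $\geq\lambda$.
\end{theorem}

\begin{proof}
By Corollaries \ref{allU} and \ref{triangle}, $U(1,\kappa)$, $E(1,\kappa)$ and $V(1,\kappa)$ hold for all $\kappa$. The first of these is amalgamation. Joint embedding follows, since all rich models are isomorphic. Suppose $a\in B^0$ and $b\in B^1$ have the same type over every rich submodel of a common submodel $M$. In the proof of Lemma \ref{up} we can then choose $C_0$ so as to identify $a$ and $b$. This gives tameness.

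Let $M\in\K^*$, let $M_0\lk M$ be rich, and let $N_0$ be a proper rich extension of $M_0$. Extending $N_0$ freely over $M$ gives a proper extension of $M$, by Lemma \ref{calculus}(5). So $\K^*$ has no maximal models, and hence it has a model of cardinality $\lambda$. By categoricity, every member of $\K$ of cardinality $\lambda$ is in $\K^*$. The larger members of $\K$ are directed unions of these.
\end{proof}

\begin{corollary}\label{upward}
$\K^*$ is categorical in every cardinal $\geq\min\{\lambda,H\}$, and $\K$ is categorical in every cardinal $\geq\lambda$.
\end{corollary}

\begin{proof}
By Theorem \ref{structure}, Fact \ref{vasey} applies to $\K^*$, and the two classes agree from $\lambda$ on.
\end{proof}

\section{Categoricity between $H$ and $\lambda$}\label{s:down}

It remains to treat the cardinals in $[H,\lambda)$. Richness depends only on the isomorphism type of a countable model, so it can be recognized by finite tuples. This lets us use Morley's method.

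\begin{proposition}\label{down}
Every $N\in\K$ of cardinality $\geq H$ belongs to $\K^*$.
\end{proposition}

\begin{proof}
By Theorem \ref{structure} we may assume that $N\lk M$ for some $M\in\K^*$. Compute colors in rich submodels of $M$.

\begin{claim}\label{witness}
For all $\bar a\in N$ and $b\in M$ there is $b'\in N$ such that $\bar ab'$ has the color of $\bar ab$.
\end{claim}

\begin{proof}[Proof of Claim \ref{witness}]
Suppose not. Expand $M$ by constants for $\bar ab$, by predicates for $N$ and for the colors, and by countably many functions. Choose the functions so that every finitely generated substructure is a rich $\K$-submodel of $M$ whose intersection with $N$ is a $\K$-submodel of $N$. Since $|N|\geq H$, Morley's method \cite[Appendix A]{Ba} gives an Ehrenfeucht--Mostowski structure $(M_1,N_1)$, generated by $\lambda$ indiscernibles lying in $N_1$, all of whose finitely generated substructures embed in the expansion of $M$. Then $N_1\lk M_1\in\K^*$, the predicates give the true colors in $M_1$, and no $b'\in N_1$ gives $\bar ab'$ the color of $\bar ab$. But $N_1$ has cardinality $\lambda$, so $\bar a$ lies in a rich submodel of $N_1$, and this submodel contains such a $b'$.
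\end{proof}

Every countable subset of $N$ lies in a countable $N_0\lk N$ which is closed under the witnesses given by the claim. A back-and-forth argument with colors shows that $N_0$ is isomorphic to a rich submodel of $M$. So $N_0$ is rich.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{structure} and Proposition \ref{down}, the classes $\K$ and $\K^*$ have the same models in all cardinals $\geq\min\{\lambda,H\}$. Apply Corollary \ref{upward} and Theorem \ref{structure}.
\end{proof}

Two questions are left open. We do not know whether $(*)$ can be removed. Nor do we know whether Theorem \ref{main} has an analogue for uncountable $\LS(\K)$; countability is essential to the proofs of Lemmas \ref{rich} and \ref{standard} and of Proposition \ref{down}.

\end{document}
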